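\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The restriction conjecture for hyperbolic 2-surfaces]{The Fourier restriction conjecture for smooth hyperbolic 2-surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier extension operator of a compact piece of a sufficiently smooth, negatively curved surface in $\R^3$ maps $L^q$ to $L^p$ whenever $p>3$ and $p>2q'$. This is the conjectured open range; the best earlier threshold was $p>22/7$. The main outside ingredient is the recent packet propagation theorem for positively curved surfaces, whose analogue for the saddle is false. We use it to reduce matters to waves that disperse in one direction only, and then to estimate these waves by moving their spectra onto an elliptic surface.
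\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth surface in $\R^3$ with surface measure $d\sigma$, and let $S_c\subset S$ be a compact piece. In its adjoint form, Stein's restriction problem is to decide for which exponents the extension operator
$$\E_{S_c}f(x):=\int_{S_c}f(\xi)e^{2\pi ix\cdot\xi}\,d\sigma(\xi)$$
satisfies
\begin{equation}\label{ext}
\|\E_{S_c}f\|_{L^p(\R^3)}\le C_{S_c,p,q}\|f\|_{L^q(S,d\sigma)}.
\end{equation}
Suppose that the Gaussian curvature vanishes nowhere. The decay rate of the Fourier transform of surface measure and Knapp's example force $p>3$ and $p\ge2q'$. The restriction conjecture predicts that these conditions suffice.

The corresponding problem for plane curves was solved by Fefferman, Stein and Zygmund \cite{F,Z}, and the case $q=2$ by Stein and Tomas \cite{To}. For positively curved surfaces, a long development starting with Bourgain \cite{Bo} led to the thresholds $p>10/3$ of Tao \cite{T03}, $p>13/4$ of Guth \cite{Gu} and $p>22/7$ of Wang and Wu \cite{WW}. In two recent preprints, OpenAI \cite{O1,O2} obtained the whole range $p>3$ for such surfaces.

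Less is known for \emph{hyperbolic} surfaces, that is, surfaces of negative Gaussian curvature. For the saddle, $p>10/3$ is due to Lee \cite{L} and Vargas \cite{V}, with the line $p=2q'$ added by Stovall \cite{St}, and $p>13/4$ is due to Cho and Lee \cite{CL} and Kim \cite{K}. The latter range was extended to general surfaces by Guo and Oh \cite{GO} and by Buschenhenke, M\"uller and Vargas \cite{BMV}. Demeter and Wu \cite{DW} reached $p>22/7$ for the saddle, and Guo, Liu and Xi \cite{GLX} proved \eqref{ext} for all smooth hyperbolic surfaces when $p>22/7$ and $p>2q'$. Craig and Stovall \cite{CS} then included the line $p=2q'$, $p>22/7$, under a finite type condition.

Our main result is the following.

\begin{thm}\label{main1}
Let $p>3$ and $p>2q'$. There is an integer $M(p,q)$ such that \eqref{ext} holds for every compact subset $S_c$ of every embedded hyperbolic surface $S\subset\R^3$ of class $C^{M(p,q)}$.
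\end{thm}

Together with \cite{O2}, this proves Stein's $L^p\to L^p$ conjecture, $p>3$, for all compact smooth surfaces in $\R^3$ with non-vanishing Gaussian curvature. We stress that our proof uses the packet theorem of the preprint \cite{O1} as a black box. It is stated as Theorem \ref{packet} below.

The surfaces satisfying the finite type condition of \cite{CS} are called \emph{admissible} there, and they include all precompact real-analytic hyperbolic surfaces. By \cite[Theorem 1.2]{CS}, for an admissible surface and $p_0>3$, the estimates \eqref{ext} with $p>p_0$, $p>2q'$ imply those with $p>p_0$, $p=2q'$. Hence:

\begin{cor}\label{endline}
For admissible hyperbolic surfaces, in particular for real-analytic ones, \eqref{ext} holds if and only if $p>3$ and $p\ge2q'$.
\end{cor}

We do not settle the line $p=2q'$, $3<p<4$, for smooth surfaces that are not admissible.

\smallskip
Let $\Sigma:=[-1,1]^2$. Following \cite{BMV}, we write $\Hyp^M$ for the class of $C^M$-functions $\phi$ on $2\Sigma$ whose Taylor polynomial of degree two at the origin is $\xi_1\xi_2$, and which satisfy $|\partial^\alpha\phi|\le10^{-5}$ for $3\le|\alpha|\le M$. For $f$ supported in $\Sigma$ we put
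$$\E_\phi f(x,t):=\int f(\xi)e^{2\pi i(x\cdot\xi+t\phi(\xi))}\,d\xi,\qquad(x,t)\in\R^2\times\R.$$
Small pieces of a hyperbolic surface are affine images of pieces of graphs of such functions, so Theorem \ref{main1} is contained in the next result.

\begin{thm}\label{main2}
Let $p>3$ and $p>2q'$. If $M=M(p,q)$ is large enough, then $\|\E_\phi f\|_{L^p(\R^3)}\le C_{p,q}\|f\|_{L^q(\Sigma)}$ for all $\phi\in\Hyp^M$.
\end{thm}

We derive it from a local estimate at the critical exponent. Let $B_R:=[-R,R]^3$.

\begin{thm}\label{main3}
For every $\ve>0$ there are $M(\ve)$ and $C_\ve$ such that, for all $\phi\in\Hyp^{M(\ve)}$ and $R\ge1$,
$$\|\E_\phi f\|_{L^3(B_R)}\le C_\ve R^\ve\|f\|_{L^2(\Sigma)}^{2/3}\|f\|_{L^\infty(\Sigma)}^{1/3}.$$
\end{thm}

To see that this suffices, let $\|f\|_3=1$. Apply Theorem \ref{main3} to the $O(\log R)$ dyadic level sets of $f$ between $R^{-1}$ and $R$, and use $\|\E_\phi f\|_\infty\le\|f\|_1$ for the rest. This gives $\|\E_\phi f\|_{L^3(B_R)}\lesssim R^{2\ve}\|f\|_3$. The $\ve$-removal theorem (\cite[Theorem 1.2]{T99}, \cite[Theorem 5.3]{K}) turns this into an $L^{p_0}\to L^{p_0}(\R^3)$ bound whenever $1/p_0<1/3-C/\log(1/\ve)$. Taking $p_0$ close to $3$, interpolating with the $L^1\to L^\infty$ bound and using H\"older's inequality on $\Sigma$, we obtain Theorem \ref{main2}.

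\bigskip
\noindent\textsc{Outline of the paper:}
For elliptic surfaces, the packet theorem shows that the $L^3$-norm of a function with spectrum in the $R^{-1}$-neighborhood of the surface is controlled by its $L^2$-averages at scale $R^{1/2}$. This is false for the saddle, as one sees by placing the spectrum along a line in the surface. In Section \ref{aux} we draw two consequences from the packet theorem: a Kakeya estimate for planks, which does not see the sign of the curvature, and a form of the elliptic estimate that is uniform in the phase.

In Section \ref{geo} we introduce square functions built on flat frequency cells of arbitrary eccentricity. The aim is to pass from one such square function to a finer one at almost no cost. By the Kakeya estimate, the $L^3$-norm of the square function is carried by planks densely filled with wave packets. If the planks are much thicker than the packets, orthogonality suffices. If they are not much larger than the packets, the cells do not interact, and in Section \ref{single} we treat each cell by an argument of Bourgain and Guth \cite{BG}.

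The main case is that of long, thin planks, studied in Section \ref{thin}. We first show that the orientation of the planks is essentially constant along a packet for a long time. Averaging along the planks then cuts the cells into thin strips, each carrying a one-dimensional dispersive wave. Modulation and complex conjugation preserve the modulus of such a wave, and we use them to place all the strips on one elliptic surface. Section \ref{proof} assembles the cases.

The decomposition by density in Lemma \ref{greedy} is taken from \cite[Section 4]{O2}; see also \cite{WZ}. The count in Lemma \ref{geometric} is a variant of Wolff's hairbrush argument \cite{W}, which is used to control orientations in \cite{O1} as well. Polynomial approximation and flat strips appear in \cite{GO}, and overlapping families of flat cells in \cite{GMO}. For the sphere and the paraboloid, Proposition \ref{elliptic} amounts to the $L^3$ square function estimate, which Temur \cite{Te} has obtained by a different route.

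\bigskip
\noindent\textsc{Convention:}
We write $X\lessapprox Y$ if $X\le C_{\delta_0}R^{\delta_0}Y$ for every $\delta_0>0$, and we assume that $R$ is large. The norm $\|\cdot\|$ without a subscript is that of $L^{3/2}(\R^3)$. The \emph{spectrum} of a function on $\R^3$ is the support of its Fourier transform, and its \emph{horizontal spectrum} is the projection of this set to the first two coordinates.

\section{Auxiliary results}\label{aux}

Let $D\subset\R^2$ be a symmetric convex body or a symmetric segment, with polar set $D^\circ$. We denote by $k_D$ the normalized Lebesgue measure on $D\times\{0\}$, and by $\tilde k_D$ a rapidly decreasing weight of bounded mass adapted to $D\times\{0\}$. Such a weight is dominated by a summable combination of translates of $k_D$, so
$$\|g*\tilde k_D\|\lesssim\|g*k_D\|\le\|g\|\qquad(g\ge0).$$
We use two standard forms of local orthogonality. If the horizontal spectra of the functions $G_i$, enlarged by $D^\circ$, have bounded overlap, then
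\begin{equation}\label{O1}
\Big|\sum_iG_i\Big|^2*k_D\lesssim\sum_i|G_i|^2*\tilde k_D.
\end{equation}
If the $G_i$ arise from $G$ by multipliers which are lattice translates of one bump function, with lattice and bump adapted to $D^\circ$, then
\begin{equation}\label{O2}
\sum_i|G_i|^2\lesssim|G|^2*\tilde k_D.
\end{equation}

\subsection{The packet theorem}
Let $q_0(\xi):=-\sqrt{1-|\xi|^2}$ and $q_1(\xi):=-1+|\xi|^2/2$. A \emph{model phase} is a function $\Phi=q_1+\zeta\,(q_0-q_1)$ on $\R^2$ with uniformly positive definite Hessian. Here $0\le\zeta\le1$ is smooth, equals $1$ on a sufficiently small disc about the origin, and is supported in the double of that disc. By the insertion lemma of \cite[Section 3.1]{O2}, every smooth germ with positive definite Hessian becomes a germ of a model phase after an affine change of $\xi$ and the addition of an affine function.

Fix a smooth $\chi\ge0$, supported in a square of side $D_0$ centered at the origin, with $\sum_{n\in\Z^2}\chi(\xi-n)^2=1$. For dyadic $\delta\le1/2$, $\nu\in\delta\Z^2$ and $z\in D_0^{-1}\delta\Z^2$, let
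$$\varphi_{\nu,z}(\xi):=(D_0\delta)^{-2}\chi\big((\xi-\nu)/\delta\big)e^{-2\pi i\delta^{-2}z\cdot\xi}.$$
Every $f\in L^2$ equals $\sum d_{\nu,z}\varphi_{\nu,z}$ with $d_{\nu,z}=(D_0\delta)^2\langle f,\varphi_{\nu,z}\rangle$. For any array $d$, put
$$\mathcal K(d):=\sup_{E,v_0,z_0}\frac{\delta^2}{|E|}\sum_{\nabla\Phi(\nu)\in v_0+E,\ z\in z_0+E}|d_{\nu,z}|^2,$$
where $E$ ranges over centered ellipses with both semiaxes at least $\delta$.

\begin{thm}[{\cite[Theorem 6.4]{O1}, as specialized in \cite[Section 3.3]{O2}}]\label{packet}
Fix a model phase $\Phi$ and $A\ge1$, and let $R=\delta^{-2}$. If $f=\sum_{|\nu|,|z|\le A}d_{\nu,z}\varphi_{\nu,z}$ with arbitrary complex coefficients, and if $\nu'\in\Z^2$, $|\nu'|\le A$, then
$$R^{-3}\sum_y\big|\E_\Phi\big(f\chi(\cdot-\nu')\big)(y)\big|^3\lessapprox\mathcal K(d)^{1/2}\,\delta^2\sum_{\nu,z}|d_{\nu,z}|^2.$$
The sum is over $y=(y',y_3)\in D_0^{-1}\Z^2\times\Z$ with $|y'|\le AR$ and $0\le y_3<R$. The constants may depend on $\Phi$, $\chi$ and $A$.
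\end{thm}

In \cite{O1,O2}, the area $|E|$ is multiplied by a small positive power of the eccentricity, which only makes the statement stronger.

\subsection{Families of planks}
A \emph{shape} is a rectangle $E\subset\R^2$ centered at the origin. The \emph{plank} of length $r$ with shape $E_P$, slope $v_P$ and base point $(x_P,t_P)$ is
$$P:=\{(x,t):t_P\le t<t_P+r,\ x+(t-t_P)v_P\in x_P+rE_P\}.$$
Replacing $E_P$ by $CE_P$ gives the plank $CP$. If $P\subset U$ are planks of the same length, then $t_P=t_U$ and
\begin{equation}\label{contain}
E_P\subset E_U,\qquad v_P\in v_U+2E_U,\qquad x_P\in x_U+rE_U.
\end{equation}
Conversely, these conditions imply $P\subset4U$.

A \emph{weighted family} $\PP$ consists of planks of one length, whose time intervals are equal or disjoint, and of masses $m_P\ge0$. We always assume that the slopes are at most $R^A$ and that the sides of the shapes lie in $[R^{-A},R^A]$, for some fixed $A$. We put $\PP[U]:=\{P\in\PP:P\subset U\}$ and
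$$m(\PP):=\sum_Pm_P,\qquad H_\PP:=\sum_P\frac{m_P}{|P|}\one_P,\qquad\Delta(\PP):=\sup_U\frac{m(\PP[U])}{|U|},$$
the supremum being over all planks $U$ of that length.

\begin{proposition}\label{kakeya}
For every weighted family, $\int H_\PP^{3/2}\lessapprox\Delta(\PP)^{1/2}m(\PP)$.
\end{proposition}

\begin{proof}
Fix a model phase, and let $\delta$ be a negative power of $R$. If $c>0$ is small, $0\le t\le c$ and $|x+t\nabla\Phi(\nu)-z|\le c\delta$, then the integrand defining $\E_\Phi(\varphi_{\nu,z}\chi(\cdot-\nu'))$ at $\delta^{-2}(x,t)$ has almost constant argument. Since $\sum_{\nu'}\chi(\cdot-\nu')\ge1$, the moduli of these integrals sum to $\gtrsim1$. We apply Theorem \ref{packet} with random signs and use Khintchine's inequality. After finitely many horizontal translations we find
$$\int_0^c\!\!\int\Big(\sum_{\nu,z}|d_{\nu,z}|^2\one_{\{|x+t\nabla\Phi(\nu)-z|\le C\delta\}}\Big)^{3/2}dx\,dt\lessapprox\mathcal K(d)^{1/2}\delta^2\sum|d_{\nu,z}|^2.$$
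Let $\mu$ be a finite measure on a bounded set of pairs $(z,v)$. As $\nabla\Phi$ is a bi-Lipschitz map of $\R^2$ onto itself, we can round each pair to some $(z,\nabla\Phi(\nu))$ with error $O(\delta)$. This gives
\begin{equation}\label{lines}
\int_0^c\!\!\int\big(\delta^{-2}\mu\{|x+tv-z|\le\delta\}\big)^{3/2}dx\,dt\lessapprox\mu(\R^4)\sup_{E,z_0,v_0}\Big(\frac{\mu((z_0+E)\times(v_0+E))}{|E|}\Big)^{1/2},
\end{equation}
with $E$ as in the definition of $\mathcal K$.

For the proposition it suffices to consider one time interval. By scaling we may take it to be $[0,c)$, so that $r=c$, and assume that all slopes and shapes are bounded. Splitting $\PP$ according to the unit square containing $x_P$, we may also assume that the $x_P$ are bounded. Take $\delta$ smaller than all sides of the $rE_P$. Let $\mu=\sum m_P\mu_P$, where $\mu_P$ is normalized Lebesgue measure on $(x_P+2rE_P)\times(v_P+E_P)$. Then $H_\PP(x,t)\lesssim\delta^{-2}\mu\{|x+tv-z|\le\delta\}$.

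Fix $E,z_0,v_0$, and let $\sigma_P:=|E_P\cap E|/|E_P|\ge R^{-O(1)}$. The $\mu_P$-measure of $(z_0+E)\times(v_0+E)$ is $O(\sigma_P^2)$. Moreover $E_P\subset C\sigma_P^{-1}E$, because a strip whose width is a fraction $\sigma$ of that of $E_P$ in the same direction contains a fraction $O(\sigma)$ of $E_P$. Thus the planks with $\sigma_P\sim\sigma$ that contribute lie in one plank of volume $O(\sigma^{-2}|E|)$, and they contribute $O(\Delta(\PP)|E|)$. Summing over the $O(\log R)$ dyadic values of $\sigma$ and using \eqref{lines} finishes the proof.
\end{proof}

A weighted family $\PP'$ is \emph{saturated with density $\rho$} if $\Delta(\PP')\lesssim\rho$ and $\PP'$ is a disjoint union of families $\PP_U\subset\PP'[U]$, $U\in\U$, with $m(\PP_U)\gtrsim\rho|U|$. We shall often use the following consequence of H\"older's inequality. If $g_U\ge0$ vanishes outside $CU$ and $\int g_U\gtrsim\rho|U|$, then
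\begin{equation}\label{holder}
\rho^{1/2}\sum_U\int g_U\lesssim\sum_U\int g_U^{3/2}\le\int\Big(\sum_Ug_U\Big)^{3/2}.
\end{equation}

\begin{lemma}\label{greedy}
Suppose that $\#\PP\le R^A$. Then $\PP$ splits into $O(\log R)$ families $\PP_i$, and has a saturated subfamily $\PP'$, of density $\rho$ say, such that $\Delta(\PP_i)^{1/2}m(\PP_i)\lesssim\rho^{1/2}m(\PP')$ for all $i$. The shapes of the planks $U\in\U$ have sides between $R^{-O(1)}$ and $R^{O(1)}$. In particular,
\begin{equation}\label{sat}
\int H_\PP^{3/2}\lessapprox\rho^{1/2}m(\PP')\lesssim\int H_\PP^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_0$ maximize $\rho_0:=m_{P_0}/|P_0|$. Then $\Delta(\PP)\le R^{O(1)}\rho_0$. Repeatedly choose a plank $U$ attaining at least half of $\Delta$ for the remaining family, and remove the set $\PP_U$ of remaining planks inside $U$. Stop when $\Delta\le R^{-A'}\rho_0$. If $A'$ is large, the remainder has a smaller value of $\Delta^{1/2}m$ than the saturated family $\{P_0\}$. Group the removed sets by the dyadic size of $\Delta$ at the time of removal. There are $O(\log R)$ groups, and each is saturated. Let $\PP'$ maximize $\Delta^{1/2}m$ among these groups and $\{P_0\}$. The bounds on the shapes hold because $U$ contains a plank of $\PP$ and $|U|\lesssim R^{A'}m(\PP)/\rho_0$. Finally, \eqref{sat} follows from Proposition \ref{kakeya} and \eqref{holder}.
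\end{proof}

To a length $r$, a shape $E$ and a slope $v$ we attach the weight
$$W(x,t):=r^{-3}|E|^{-1}\big(1+|t|/r+\|x+tv\|_{rE}\big)^{-100},$$
where $\|\cdot\|_{rE}$ is the norm with unit ball $rE$.

\begin{lemma}\label{nikodym}
Let $W_j$ be at most $R^A$ such weights, with a common length and with shapes and slopes as for a weighted family. Then $\|\sum_jg_j*W_j\|\lessapprox\|\sum_jg_j\|$ for all $g_j\ge0$.
\end{lemma}

\begin{proof}
The claim does not depend on $r$. Decomposing $W_j$ dyadically, we may thus replace it by the normalized indicator of $P_j^0:=\{|t|\le r,\ x+tv_j\in rE_j\}$. Tile $\R^3$ by planks $P$ with data $(r,E_j,v_j)$ and $t_P\in r\Z$. Then $P+P_j^0$ lies in a plank $\tilde P\supset P$ of length $3r$, to which we give the mass $\int_Pg_j$. These planks form three weighted families, and the sum of their functions $H$ dominates the sum of the convolutions. Localizing to cubes of side $rR^{A+1}$, we may assume that there are $R^{O(1)}$ planks. Now apply the first inequality in \eqref{sat}, and then \eqref{holder} with $g_U=\sum_{\tilde P\in\PP_U}g_j\one_P$.
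\end{proof}

\subsection{A uniform estimate for elliptic surfaces}
Theorem \ref{packet} concerns one phase at a time, whereas we need uniform constants. We obtain them by a gluing argument.

\begin{proposition}\label{elliptic}
Let $\mathfrak H$ be a set of smooth functions on $\{|\eta|<2\}$ that is bounded in every $C^k$, and let $\delta_0>0$. There are $\sigma_0>0$ and $C$ with the following property. Let $\psi(\eta)=|\eta|^2/2+\sigma h(\eta)$ with $h\in\mathfrak H$ and $|\sigma|\le\sigma_0$, and let $R\ge1$. If finitely many functions $G_i\in L^2(\R^3)$ have spectrum in $\{|\eta|\le1,\ |\eta_3-\psi(\eta)|\le1/R\}$, then
\begin{equation}\label{ell}
\Big\|\sum_i|G_i|^2\Big\|\le CR^{\delta_0}\Big\|\sum_i|G_i|^2*k_{B(0,R^{1/2})}\Big\|.
\end{equation}
\end{proposition}

\begin{proof}
By the Khintchine--Kahane inequality it suffices to treat one function $G$.

\emph{Step 1: a fixed phase.} Let $\Phi$ be a model phase and $R=\delta^{-2}$, and let $G$ have spectrum in $\{|\xi|\le A,\ |\xi_3-\Phi(\xi)|\le A/R\}$. Define $G_\nu$ by the multiplier $\chi((\xi-\nu)/\delta)$. Let $W_\nu$ be the weight with data $(R,[-\delta,\delta]^2,\nabla\Phi(\nu))$, and put $g:=\sum_\nu|G_\nu|^2*W_\nu$. We expand
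$$G(x,t)=\sum_{k\ge0}\frac{(2\pi it/R)^k}{k!}\E_\Phi f_k(x,t),\qquad f_k(\xi):=\int\hat G(\xi,\xi_3)\big(R(\xi_3-\Phi(\xi))\big)^kd\xi_3.$$
For $y_0$ in a fundamental domain of $D_0^{-1}\Z^2\times\Z$ and $\nu'\in\Z^2$, consider
$$f(\xi):=f_k(\xi)\chi(\xi-\nu')e^{2\pi iy_0\cdot(\xi,\Phi(\xi))}.$$
Its coefficient $d_{\nu,z}$ is the value at $(Rz,0)$ of a function obtained from $G_\nu$ by a multiplier. On the spectrum of $G_\nu$, this multiplier agrees with a bump function adapted to the $\delta\times\delta\times\delta^2$ box around that spectrum, with bounds $C^{k+1}$. Let $T_{\nu,z}$ be the plank with data $(1,[-\delta,\delta]^2,\nabla\Phi(\nu))$ and base point $(z,0)$. It follows that
$$|d_{\nu,z}|^2\le C^{k+1}(|G_\nu|^2*W_\nu)(Ry)\qquad(y\in T_{\nu,z}).$$

For $|z|$ larger than a suitable constant, integration by parts shows that the term $(\nu,z)$ contributes $O((|z|/\delta)^{-100}|d_{\nu,z}|)$ to $\E_\Phi(f\chi(\cdot-\nu'))$ on $[0,R]^3$. We give the remaining $T_{\nu,z}$ the masses $\delta^2|d_{\nu,z}|^2$. For any subfamily, $\mathcal K\lesssim\Delta$. Applying Theorem \ref{packet} to each family $\PP_i$ of Lemma \ref{greedy} and using \eqref{sat}, we may therefore replace the right-hand side in that theorem by $\int H_\PP^{3/2}$. Here $H_\PP(y)\le C^{k+1}g(Ry)$. Sum over $\nu'$, integrate in $y_0$ and sum over $k$ to get
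$$\int_{[0,R]^3}|G|^3\lessapprox\int g(y)^{3/2}(1+|y|/R)^{-10}\,dy.$$
Summing over translates of the cube gives $\|G\|_3^2\lessapprox\|g\|$. By Lemma \ref{nikodym} and \eqref{O2}, this implies \eqref{ell} for $\Phi$. By the insertion lemma, \eqref{ell} then holds for any fixed smooth phase with positive definite Hessian at $0$, provided the horizontal spectrum lies in a small neighborhood of $0$. Indeed, the change of variables involved is a modulation combined with a fixed linear map preserving horizontal planes.

\emph{Step 2: uniformity.} If the proposition fails, there are $|\sigma_n|\le2^{-n^2}$, $h_n\in\mathfrak H$, $R_n$ and $G_n$ that violate \eqref{ell} with $C=2^{n^2}$. Let $\rho_n:=10^{-n}$ and $p_n:=(4\rho_n,0)$. Take $\chi_0\in C_c^\infty(B(0,2))$ equal to $1$ on the unit disc, and put
$$\psi_\infty(\eta):=\tfrac12|\eta|^2+\sum_n\sigma_n\rho_n^2(\chi_0h_n)\big((\eta-p_n)/\rho_n\big).$$
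The summands have disjoint supports, the series converges in every $C^k$, and $D^2\psi_\infty(0)$ is the identity. On $B(p_n,\rho_n)$, the function $\psi_\infty$ is a parabolic rescaling of $|\eta|^2/2+\sigma_nh_n$, up to an affine function. For large $n$ we apply Step 1 to $\psi_\infty$ and the rescaled function $G_n$, with $R=R_n/\rho_n^2$. The radius $R^{1/2}$ corresponds to $R_n^{1/2}$ under the rescaling, and we get $2^{n^2}\lesssim\rho_n^{-2\delta_0}$. This is a contradiction.
\end{proof}

\section{Geometric background on flat cells}\label{geo}

\subsection{Reduction to polynomial phases}
Fix a small $\ve>0$, and put
$$d:=\lceil2/\ve\rceil,\qquad M:=d+1,\qquad\beta:=R^{-\ve}.$$
It suffices to prove Theorem \ref{main3} with the factor $R^{C_0\ve}$, where $C_0$ is absolute. We cut $\Sigma$ into squares of side $\beta$ and rescale each of them parabolically, normalizing the Hessian at its center. This costs an absolute power of $\beta^{-1}$. On $\Sigma$, the new phase differs by $O(\beta^{d-1})=O(1/R)$ from its Taylor polynomial, which we now denote by $\phi$:
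\begin{equation}\label{poly}
\phi(\xi)=\xi_1\xi_2+\sum_{3\le|\alpha|\le d}c_\alpha\beta^{|\alpha|-2}\xi^\alpha,\qquad|c_\alpha|\lesssim1.
\end{equation}
Multiply the extension of $f$ by $\chi_1(t/R)$, where $\chi_1$ is a Schwartz function with $|\chi_1|\ge1$ on $[-1,1]$ and with compactly supported Fourier transform. The resulting function $F$ has spectrum in $\{\xi\in\Sigma,\ |\xi_3-\phi(\xi)|\lesssim1/R\}$. If $F_\Omega$ denotes its Fourier projection to $\Omega\times\R$, then
\begin{equation}\label{L2}
\|F_\Omega\|_2^2\sim R\int_\Omega|f|^2.
\end{equation}
We normalize $\|f\|_2^2\|f\|_\infty=1$, so that $\|f\|_2\lesssim1$, and we have to show that
\begin{equation}\label{goal}
\|F\|_3^3\lesssim R^{C_0\ve}.
\end{equation}

From now on, implicit constants may depend on $\ve$, and exponents denoted by $C$ may depend on $d$ only. We choose $\ve'>0$ very small in terms of $d$ and fix dyadic numbers
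$$K_i\sim R^{\ve(\ve')^{8-i}},\qquad i=1,\dots,7.$$
Thus $K_i^C\ll K_{i+1}$ and $K_7^C\ll\beta^{-1}$ for all exponents $C$ that occur.

For $|\xi|\le\beta^{-1/2}$, the Hessian of $\phi$ is close to that of $\xi_1\xi_2$ and $|D^3\phi|\lesssim\beta$. In particular, $\nabla\phi$ is bi-Lipschitz there. Let $n,u$ be an orthonormal basis and $|h|\le\beta^{-1/3}$. We parametrize the line $\ell=\{v:v\cdot n=h\}$ by $v(s):=hn+su$, and put
\begin{equation}\label{curve}
\gamma(s):=(\nabla\phi)^{-1}(v(s)),\qquad c(s):=\partial_n^2\phi(\gamma(s)).
\end{equation}

\begin{lemma}\label{approx}
On any fixed bounded interval, $c(s)=p(s)+O(R^{-2})$ for a polynomial $p$ of degree at most $d$.
\end{lemma}

\begin{proof}
By \eqref{poly}, $\phi(\xi)=\beta^{-2}\phi_1(\beta\xi)$, where $\phi_1$ has bounded coefficients and quadratic part $\xi_1\xi_2$. Hence $c(s)=(\partial_n^2\phi_1\circ(\nabla\phi_1)^{-1})(\beta v(s))$, and $|c^{(d+1)}|\lesssim\beta^{d+1}\le R^{-2}$.
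\end{proof}

\subsection{Systems of cells}

\begin{defn}
A parallelogram $\omega$ is \emph{flat} if
$$|\langle D^2\phi(\xi)\zeta,\zeta'\rangle|\lesssim|\omega|\qquad(\xi\in\omega,\ \zeta,\zeta'\in\omega-\omega).$$
An \emph{$r$-system} $\F$ consists of flat parallelograms $\omega_j$ of area $\sim1/r$ in a bounded region, called \emph{cells}, and of measurable sets $\Omega_j\subset\omega_j$. We require that for each fixed factor the dilates of the cells have bounded overlap. We put $F_j:=F_{\Omega_j}$ and
$$\N(\F):=\int\Big(\sum_j|F_j|^2\Big)^{3/2}.$$
\end{defn}

The constants in this definition deteriorate when we pass from one system to the next. This will happen $O_\ve(1)$ times, so we do not track them. Given an $r$-system, we write $\N[\Lambda]$ for $\N(\F')$, where $\F'$ is some $\Lambda r$-system with constants controlled by those of $\F$. We always obtain $\F'$ by covering each $\omega_j$ with smaller flat parallelograms that lie in a bounded dilate of $\omega_j$ and whose dilates have bounded overlap.

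Since $\phi$ is a polynomial, bounded dilates of flat parallelograms are flat. So we can enlarge the cells to rectangles with dyadic sides. After splitting $\F$ into $O(\log R)$ parts, we may and do assume that all cells are $a\times b$ rectangles, where
$$b\le a\lesssim1,\qquad ab=1/r,\qquad r\lesssim R.$$
Flatness then means that $|\partial_{n_j}^2\phi|\lesssim b/a$ on $\omega_j$, where $n_j$ is the direction of the long side.

Let $\xi_j$ be the center of $\omega_j$, let $v_j:=\nabla\phi(\xi_j)$, and let $E_j$ be the rectangle $\omega_j-\xi_j$ rotated by a right angle. Then $rE_j$ is comparable to $(\omega_j-\xi_j)^\circ$, and flatness gives $\nabla\phi(2\omega_j)\subset v_j+CE_j$. As $\nabla\phi$ is injective with Jacobian of size $1$, for every shape $E$ and every $v$ we have
\begin{equation}\label{count}
\#\{j:E_j\subset E,\ v_j\in v+2E\}\lesssim r|E|.
\end{equation}

For each $j$, tile $\R^3$ by the planks $\{t\in[kr,(k+1)r),\ x+tv_j\in E'\}$, where $k\in\Z$ and $E'$ runs through a grid of translates of $rE_j$. We call them the \emph{tiles} of $j$, and give the tile $P$ the mass $m_P:=\int_P|F_j|^2$. Let $\PP$ be the weighted family of all tiles of all $j$. By \eqref{L2}, $m(\PP)\lesssim R$.

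The spectrum of $F_j$ lies in a box dual to its tiles. Hence $|F_j|^2\lesssim|F_j|^2*W_j$ for the weight $W_j$ with data $(r,E_j,v_j)$. Up to constants, the right-hand side does not change if $|F_j|^2$ is replaced by its averages on the tiles. Thus Lemma \ref{nikodym} yields
\begin{equation}\label{NH}
\N(\F)\lessapprox\int H_\PP^{3/2}.
\end{equation}

\subsection{Subdividing cells without loss}
In the rest of this section, and in Sections \ref{single} and \ref{thin}, we assume that $rK_7^2\lesssim R$.

\begin{lemma}\label{refine}
Let $\PP_U\subset\PP[U]$, $U\in\U$, be disjoint families with $m(\PP_U)\gtrsim\rho|U|$, and let $1\le\Lambda\le K_7^2$. Each of the following conditions implies
$$\rho^{1/2}\sum_Um(\PP_U)\lessapprox\N[\Lambda].$$
\begin{enumerate}
\item Each $\omega_j$ that occurs is covered by a grid of flat translates of a centered parallelogram $\omega_j'$ of area $\sim1/(\Lambda r)$, contained in a bounded dilate of $\omega_j$. Moreover, $(\omega_j')^\circ\subset CrE_U$ whenever $\PP_U$ contains a tile of $j$.
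\item Both sides of every $E_U$ are at least $\Lambda b$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), put $D_j:=(\omega_j')^\circ$ and $g_U:=\sum_{P\in\PP_U}(|F_j|^2\one_P)*k_{D_j}$, where $j$ is the index of $P$. Then $g_U$ vanishes outside $CU$ and has integral $m(\PP_U)$. Write $F_j=\sum_{\omega'}F_{j,\omega'}$ according to the grid, and let $W_{\omega'}$ be the weight of length $\Lambda r$ attached to the new cell $\omega'$. By \eqref{O1},
$$\sum_Ug_U\le\sum_j|F_j|^2*k_{D_j}\lesssim\sum_{j,\omega'}|F_{j,\omega'}|^2*\tilde k_{D_j}\lesssim\sum_{j,\omega'}|F_{j,\omega'}|^2*W_{\omega'}.$$
The last step uses $|F_{j,\omega'}|^2\lesssim|F_{j,\omega'}|^2*W_{\omega'}$ and $W_{\omega'}*\tilde k_{D_j}\lesssim W_{\omega'}$. Now apply \eqref{holder} and Lemma \ref{nikodym}.

In case (2), let $\omega_j'$ be the rectangle parallel to $\omega_j$ with sides
$$a':=\max\{a/\Lambda,(ab/\Lambda)^{1/2}\},\qquad b':=\min\{b,(ab/\Lambda)^{1/2}\}.$$
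Then $a'b'=1/(\Lambda r)$ and $b'/a'\ge b/a$, so the new cells are flat. Also $1/a'\le\Lambda rb$, and $1/b'$ equals $ra$ or $1/a'$. Hence $(\omega_j')^\circ\subset Cr(E_j+B(0,\Lambda b))\subset CrE_U$, and (1) applies.
\end{proof}

\section{The estimate for a single cell}\label{single}

We use the trilinear restriction theorem of Bennett, Carbery and Tao \cite[Theorem 1.16]{BCT} in the following form. Let $S_1,S_2,S_3$ be bounded pieces of uniformly smooth graphs whose unit normals satisfy $|\det(n_1,n_2,n_3)|\ge\kappa$. If $G_i$ has spectrum in the $O(1/K)$-neighborhood of $S_i$, and $B$ is a cube of side $K$, then
\begin{equation}\label{BCT}
\int_B|G_1G_2G_3|\le C_{\delta_0}\kappa^{-C}K^{\delta_0-3/2}\prod_i\|G_i\|_2\qquad(\delta_0>0).
\end{equation}
The polynomial dependence on $\kappa$ follows from the case $\kappa\sim1$ by cutting the $S_i$ into pieces of diameter $\kappa^C$ and making an affine change of variables.

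\begin{proposition}\label{onecell}
We have
$$\sum_j\|F_j\|_3^3\lessapprox\N[K_5]+\N[K_5^2]+K_5^C\N[K_6^2]+K_6^C\N[K_7^2].$$
\end{proposition}

\begin{proof}
Fix $j$. Map $\omega_j$ affinely to a unit square, multiply $\phi$ by $r$ and subtract its affine part. The result is a polynomial with bounded coefficients and Hessian determinant $\sim-1$. Split $\Omega_j$ into $O(1)$ pieces and make a further affine change of bounded distortion. We are then dealing with a function $G$ with spectrum in $\{|\xi|\le1,\ |\xi_3-\tilde\phi(\xi)|\lesssim K_7^{-2}\}$, where $\nabla\tilde\phi(0)=0$ and the Hessian of $\tilde\phi$ is within $10^{-3}$ of that of $\xi_1\xi_2$ for $|\xi|\le100$.

Define $\gamma$ and $c$ by \eqref{curve} with $\tilde\phi$ in place of $\phi$, for $|h|,|s|\le3$. Lines of slopes correspond to each other under the rescaling, and $c$ is multiplied by a factor $O(r)$. So Lemma \ref{approx} still holds, with error $O(1/R)$. Differentiating \eqref{curve}, we get
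\begin{equation}\label{gammaprime}
\gamma'(s)\cdot u=c(s)/\det D^2\tilde\phi(\gamma(s)),\qquad|\gamma'(s)|\sim1.
\end{equation}

Let $\sigma,\tau,\theta$ denote dyadic squares of sides $K_5^{-1},K_6^{-1},K_7^{-1}$, and let $G_\sigma,G_\tau,G_\theta$ be the Fourier projections of $G$. Consider also strips of length $20$ and width $C_1/K_5$, with centers at the foot of the perpendicular from the origin, and with directions $n$ and offsets in $K_5^{-1}$-nets. Let $\mathcal S$ consist of those on which $|\partial_n^2\tilde\phi|\le C_2/K_5$. The constants $C_1,C_2$ are large. These strips are flat. If a bounded dilate of one of them contains $\xi$, then $n$ is within $O(1/K_5)$ of one of the two null directions of $D^2\tilde\phi(\xi)$. So the dilates have bounded overlap. Put $G_S:=\sum_{\tau\subset S}G_\tau$ for $S\in\mathcal S$. Since $\sum x_i^{3/2}\le(\sum x_i)^{3/2}$, it suffices to prove
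\begin{equation}\label{BGineq}
\|G\|_3^3\lessapprox\sum_{S\in\mathcal S}\|G_S\|_3^3+\sum_\sigma\|G_\sigma\|_3^3+K_5^C\Big\|\sum_\tau|G_\tau|^2\Big\|^{3/2}+K_6^C\Big\|\sum_\theta|G_\theta|^2\Big\|^{3/2}.
\end{equation}

Tile $\R^3$ by cubes $B$ of side $K_6$, and let $W(y):=K_6^{-3}(1+|y|/K_6)^{-100}$. For fixed $B$, put
$$b_\tau:=\sup_B|G_\tau|,\qquad b_*:=\max_\tau b_\tau,\qquad X_B:=\inf_B\sum_\tau|G_\tau|^2*W.$$
Then $b_*^2\lesssim X_B$ and $\sum_B|B|X_B^{3/2}\lesssim\|\sum_\tau|G_\tau|^2\|^{3/2}$. Call $\tau$ \emph{significant} if $b_\tau\ge K_6^{-2}b_*$. The other squares contribute $O(b_*)$ in total on $B$, which is acceptable. Consider the line through two points, at maximal distance, among the slopes $\nabla\tilde\phi$ at the centers of the significant squares. Either all these slopes are within $O(1/K_6)$ of a line $\ell$, or three significant squares $\tau_1,\tau_2,\tau_3$ are transversal with $\kappa\gtrsim K_6^{-2}$.

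\smallskip
\textbf{Case A: three transversal squares.} On $B$ we have $|G|^3\lesssim K_6^C\prod_i(|G_{\tau_i}|*W)$. There are $K_6^C$ triples, so we need only bound $\int\prod_i|G_{\tau_i}(y-y_i)|\,dy$ uniformly in the $y_i$. Cover $\R^3$ by cubes $B'$ of side $K_7$, with bump functions $\chi_{B'}$ whose spectra lie in $B(0,1/K_7)$. Orthogonality and H\"older's inequality give
$$\sum_{B'}K_7^{-3/2}\|\chi_{B'}G_{\tau_i}(\cdot-y_i)\|_2^3\lesssim\Big\|\sum_\theta|G_\theta|^2\Big\|^{3/2}.$$
Together with \eqref{BCT}, this bounds the total contribution of Case A by the last term of \eqref{BGineq}.

\smallskip
In the remaining cases, each significant $\tau$ lies within $O(1/K_6)$ of a point $\gamma(s_\tau)$ on the curve associated with $\ell$.

\smallskip
\textbf{Case B: $|c|\le1/K_5$ on $[-3,3]$.} By \eqref{gammaprime}, the curve lies within $O(1/K_5)$ of a segment of length $\sim1$ parallel to $n$. On this segment $|\partial_n^2\tilde\phi|\lesssim1/K_5$, and since $\tilde\phi$ is a polynomial, the same holds on any bounded extension of it. Thus all significant squares lie in one $S\in\mathcal S$, and $|G|\le|G_S|+O(b_*)$ on $B$.

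\smallskip
\textbf{Case C: $\sup|c|>1/K_5$.} Factoring the polynomial that approximates $c$, we see that $|c|\gtrsim K_5^{-d-1}$ outside $O(1)$ intervals of length $1/K_5$. Let $G'_\sigma$ be the sum of the $G_\tau$ over the significant $\tau\subset\sigma$. The corresponding $s_\tau$ lie in an interval $I_\sigma$ of length $O(1/K_5)$, and any interval of length $1/K_5$ meets $O(1)$ of the $I_\sigma$. So all but $O(1)$ of the $\sigma$ are \emph{good}, meaning that $|c|\gtrsim K_5^{-d-1}$ on $I_\sigma$. Singling out the largest good term at each point, we get on $B$
$$|G|\lesssim b_*+\max_\sigma|G_\sigma|+K_5^2\max_{\sigma,\sigma'}|G'_\sigma G'_{\sigma'}|^{1/2},$$
where the last maximum is over good squares with $\operatorname{dist}(I_\sigma,I_{\sigma'})\ge1/K_5$.

Fix such a pair and let $\Gamma:=(\gamma,\tilde\phi(\gamma))$. Along $\Gamma$, the linear forms $\xi\cdot u$ and $\xi_3-h\,\xi\cdot n$ have the derivatives $\gamma'\cdot u$ and $s\,\gamma'\cdot u$. By \eqref{gammaprime}, $\gamma'\cdot u$ has constant sign and size at least $K_5^{-C}$ on each of $I_\sigma,I_{\sigma'}$. Suppose that $s_1,s_2\in I_\sigma$, $s_1',s_2'\in I_{\sigma'}$ and
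$$\Gamma(s_1)+\Gamma(s_1')=\Gamma(s_2)+\Gamma(s_2')+O(1/K_6).$$
Let $X:=(\gamma(s_1)-\gamma(s_2))\cdot u$, and define $X'$ likewise. Then $X+X'$ and $\bar sX+\bar s'X'$ are $O(1/K_6)$ for some $\bar s\in I_\sigma$ and $\bar s'\in I_{\sigma'}$. Therefore $|s_1-s_2|+|s_1'-s_2'|\le K_5^C/K_6$. This shows that the $1/K_6$-neighborhoods of the spectra of the products $G_\tau G_{\tau'}$ in $G'_\sigma G'_{\sigma'}$ overlap at most $K_5^C$ times. Plancherel's theorem gives $\int_B|G'_\sigma G'_{\sigma'}|^2\lesssim K_5^C|B|X_B^2$, and so
$$\int_B|G'_\sigma G'_{\sigma'}|^{3/2}\lesssim K_5^C|B|X_B^{3/2}.$$
Summing over the pairs and the cubes proves \eqref{BGineq}.
\end{proof}

\section{Long thin planks}\label{thin}

In this section $\PP'=\bigcup_{U\in\U}\PP_U$ is a finite saturated family of tiles with density $\rho$. We assume that all $E_U$ have the same sides $l\ge w$, where $l\le R^{O(1)}$ and
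\beg{equation}\label{thincase}
b\le w<K_1b,\qquad lw>K_4ab.
\end{equation}

\begin{proposition}\label{thinprop}
Under these assumptions,
$$\rho^{1/2}m(\PP')\lessapprox\N[K_1]+K_1^C\N[K_2^2]+K_2^C\N[K_3]+K_4^C\sum_j\|F_j\|_3^3.$$
\end{proposition}

We put
$$\lambda:=b/a,\qquad N:=K_2^3,\qquad\vartheta_0:=K_3w/l.$$
By \eqref{thincase}, $l\ge Na$ and $\vartheta_0\le\lambda/N$. The \emph{axis} of $U$ is the direction of the long side of $E_U$. For each $j$ we group the tiles into \emph{blocks} $Q$, each consisting of $N\times N\times N$ adjacent tiles. If $P,P'$ are in one block, then $v_P=v_{P'}$, $E_P=E_{P'}$, and
\begin{equation}\label{block}
|t_{P'}-t_P|\le Nr,\qquad x_{P'}-x_P+(t_{P'}-t_P)v_P\in2NrE_P.
\end{equation}

\subsection{The geometric lemma}

\begin{lemma}[The Geometric Lemma]\label{geometric}
Either $\rho^{1/2}m(\PP')\lessapprox K_2^C\N[K_3]$, or the following holds. There are $\U'\subset\U$, families $\PP'_U\subset\PP_U$ for $U\in\U'$, and a direction $u_Q$ for each block $Q$, such that
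$$m(\PP'_U)\gtrsim\rho|U|,\qquad\sum_{U\in\U'}m(\PP'_U)\gtrsim m(\PP'),$$
and the axis of $U$ is within $\vartheta_0$ of $u_Q$ whenever $Q$ contains a tile of $\PP'_U$.
\end{lemma}

\begin{proof}
Call a plank $V$ of length $r$ \emph{thick} if both sides of $E_V$ are at least $K_3b$. As long as there is a thick $V$ containing remaining tiles of mass at least $N^{-6}\rho|V|$, remove these tiles. If this removes at least a quarter of $m(\PP')$, then Lemma \ref{refine}(2) gives the first alternative.

Otherwise, discard also those $\PP_U$ that have lost more than half of their mass. Let $\U'$ index the others, and keep the notation $\PP_U$ for their surviving tiles. These carry at least half of $m(\PP')$, and the surviving tiles in any thick $V$ have mass less than $N^{-6}\rho|V|$.

In each block $Q$ containing a surviving tile, choose one such tile $P_Q$. Let $U_Q$ be the plank with $P_Q\in\PP_{U_Q}$, and let $u_Q$ be its axis. Fix $U\in\U'$. The \emph{partner} of a tile $P\in\PP_U$ in the block $Q$ is $U_Q$, and $P$ is \emph{twisted} if the axes of $U$ and $U_Q$ differ by more than $\vartheta_0$. It suffices to show that the twisted tiles carry at most half of $m(\PP_U)$, for then the other tiles can serve as $\PP'_U$.

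Suppose not. Then there are $\vartheta\ge\vartheta_0$ and a time $t'$ for which the tiles of $\PP_U$ whose partner $U'$ has $t_{U'}=t'$ and makes an angle $\sim\vartheta$ with $U$ have mass
$$\gtrsim\rho r^3lw/(N\log R).$$
If $P$ has the partner $U'$, then \eqref{contain} and \eqref{block} give, in addition to \eqref{contain} for $P\subset U$,
\begin{equation}\label{partner}
E_P\subset E_{U'},\qquad v_P\in v_{U'}+2E_{U'},\qquad x_P\in x_{U'}+(t'-t_U)v_{U'}+CNrE_{U'}.
\end{equation}
So the tiles with a given partner $U'$ lie in one plank whose shape is comparable to $N(E_U\cap E_{U'})$. This shape has area $O(N^2w^2/\vartheta)$. Since $\Delta(\PP')\lesssim\rho$, these tiles have mass $O(\rho r^3N^2w^2/\vartheta)$. Consequently there are
$$\gtrsim l\vartheta/(wN^3\log R)$$
different partners.

Let $E$ be the $l\times l\vartheta$ rectangle with the axis of $U$. Then $E_U$ and all these $E_{U'}$ lie in $CE$. By \eqref{contain} and \eqref{partner},
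$$v_{U'}\in v_U+CE,\qquad x_{U'}\in x_U-(t'-t_U)v_U+CNrE.$$
Hence the partners all lie in one plank $V$ with shape $CNE$, which is thick because $l\vartheta\ge K_3w\ge K_3b$. The families $\PP_{U'}$ are disjoint, so $V$ contains surviving tiles of mass
$$\gtrsim\frac{l\vartheta}{wN^3\log R}\,\rho r^3lw\sim\frac{\rho|V|}{N^5\log R}.$$
This contradicts the bound $N^{-6}\rho|V|$.
\end{proof}

From now on we assume the second alternative. Consider the lines $\ell=\{v:v\cdot n=h\}$ whose direction $u=n^\perp$ lies in a $\vartheta_0$-net and for which $h\in K_3w\Z$. Assign each $U\in\U'$ to such a line, with $u$ within $\vartheta_0$ of the axis of $U$ and $|v_U\cdot n-h|\le K_3w$. Put $I_u:=[-N/b,N/b]\,u$. Since $Na\le l$ and $Na\vartheta_0\le w$,
\begin{equation}\label{segment}
I_u\subset CrE_U.
\end{equation}
If $\PP'_U$ contains a tile of $j$, then \eqref{contain} implies
\begin{equation}\label{near}
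|\nabla\phi(\xi)\cdot n-h|\lesssim K_3w\quad(\xi\in2\omega_j),\qquad\angle(n,n_j)\lesssim K_1\lambda.
\end{equation}
In particular, $|\partial_n^2\phi|\lesssim K_1\lambda$ on $2\omega_j$. We call the tile \emph{null} if $|\partial_n^2\phi|\le\lambda/K_1$ on $\omega_j$, and \emph{dispersive} otherwise.

\subsection{Null tiles}
Consider a null tile of $j$ in $\PP'_U$. Rescale $\omega_j$ to a unit square, and let $\tilde\phi$ be the rescaled phase and $\tilde n$ the unit vector corresponding to $n$. Since chords of $\omega_j$ have length $O(a)$, we have $|\partial_{\tilde n}^2\tilde\phi|\lesssim ra^2\lambda/K_1=1/K_1$ on the square. Thus $\tilde n$ is within $O(1/K_1)$ of one of the two null directions of $D^2\tilde\phi$ at the center. We number these directions, and say accordingly that the tile is of type $1$ or $2$.

The strips of width $1/K_1$ parallel to that null direction are flat, and they depend only on $j$ and the type. The polar set of such a strip, once centered, lies within $O(1)$ of $[-CK_1,CK_1]\tilde n^\perp$. In the original coordinates it therefore lies in $CrE_j+[-CK_1/b,CK_1/b]u$, and hence in $CrE_U$ by \eqref{segment}.

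In each $\PP'_U$, keep only the heaviest of the three classes: type $1$, type $2$, or dispersive. By Lemma \ref{refine}(1), the planks for which a null class was kept contribute $\lessapprox\N[K_1]$ to $\rho^{1/2}\sum m(\PP'_U)$. We may thus assume that all tiles in the $\PP'_U$ are dispersive.

\subsection{Transference to an elliptic surface}
Let $\Q_\ell$ be the set of blocks containing a tile of $\PP'_U$ for some $U$ assigned to $\ell$. By the Geometric Lemma and \eqref{near},
\begin{equation}\label{overlap}
\text{each block belongs to $O(1)$ of the sets $\Q_\ell$.}
\end{equation}
For a block $Q$ of $j$, choose a Schwartz function $\chi_Q$ adapted to $Q$, with $|\chi_Q|\ge1$ on $Q$ and with spectrum in a small multiple of the dual box. Put $G_Q:=\chi_QF_j$. By flatness, the spectrum of $G_Q$ lies in
$$\{\xi\in2\omega_j,\ |\xi_3-\phi(\xi)|\lesssim1/(Nr)\}.$$
By \eqref{segment}, the functions $g_U:=\sum_{P\in\PP'_U}(|F_j|^2\one_P)*k_{I_u}$ vanish outside $CU$. Applying \eqref{holder} for each $\ell$, we obtain
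\begin{equation}\label{groups}
\rho^{1/2}\sum_Um(\PP'_U)\lesssim\sum_\ell\Big\|\sum_{Q\in\Q_\ell}|G_Q|^2*k_{I_u}\Big\|^{3/2}.
\end{equation}
Cut each $\omega_j$ into rectangles $\theta$ of sides $a/K_2$ and $b/K_2$, and write $F_j=\sum_\theta F_{j,\theta}$. These pieces form a $K_2^2r$-system.

\begin{lemma}\label{transfer}
For every $\ell$, the set $\Q_\ell$ splits into $O(K_1^3)$ classes $\Q$. For each class, either its blocks belong to at most $K_4^2$ indices $j$, or
\begin{equation}\label{transf}
\Big\|\sum_{Q\in\Q}|G_Q|^2*k_{I_u}\Big\|\lessapprox K_1^C\Big\|\sum_{Q\in\Q}\sum_\theta|\chi_QF_{j,\theta}|^2\Big\|.
\end{equation}
\end{lemma}

Proposition \ref{thinprop} follows from this lemma. Indeed, a class of the first kind contributes at most $K_4\sum_j\int|F_j|^3(\sum_Q|\chi_Q|^2)^{3/2}$ to \eqref{groups}, where $Q$ runs over its blocks of index $j$. By \eqref{overlap}, $\sum_\ell\sum_{Q\in\Q_\ell}|\chi_Q|^2\lesssim1$ for each fixed index $j$. Using $\sum x_i^{3/2}\le(\sum x_i)^{3/2}$, we bound the total contributions of the two kinds by $K_4^C\sum_j\|F_j\|_3^3$ and $K_1^C\N[K_2^2]$.

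\begin{proof}[Proof of Lemma \ref{transfer}]
\emph{Step 1: the classes.} Let $p$ be the polynomial of Lemma \ref{approx} for $\ell$, on a bounded interval containing all values of $s(\xi):=\nabla\phi(\xi)\cdot u$ that occur. Let $j$ be the index of a block in $\Q_\ell$. By \eqref{near}, each $\xi\in2\omega_j$ is within $O(K_3w)$ of $\gamma(s(\xi))$. As $|D^3\phi|\lesssim\beta$, $w\lesssim K_1\lambda$ and $\lambda\gtrsim1/r$, we get
\begin{equation}\label{cp}
\partial_n^2\phi(\xi)=p(s(\xi))+O(\lambda/N)\qquad(\xi\in2\omega_j).
\end{equation}
The set $s(2\omega_j)$ is an interval of length $O(a)$ containing $s_j:=v_j\cdot u$. It lies in one of the $O(1)$ components $J$ of $\{|p|\le CK_1\lambda\}$ in our bounded interval.

If $|J|\le K_4a$, the blocks with $s_j\in J$ form one class. By \eqref{count} and \eqref{near}, they belong to $O(r\cdot K_4a\cdot K_3w)\le K_4^2$ indices.

If $|J|>K_4a$, divide $J$ into $K_1^3$ equal intervals $J'$, and form a class $\Q$ from the blocks with $s_j\in J'$. Fix such a nonempty class. Let $s_0$ be the midpoint of $J'$ and write $|J'|=\Lambda a$, so that $K_4K_1^{-3}\le\Lambda\lesssim R$. By Markov's inequality for polynomials, $|p^{(k)}|\lesssim K_1\lambda|J|^{-k}$ on $J$. Since the tiles are dispersive, \eqref{cp} shows that $|p|\ge\lambda/(2K_1)$ at a point of $J$ within $O(a)$ of $J'$. It follows that
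\begin{equation}\label{pq}
p(s_0+\Lambda ay)=\pm\kappa^2\lambda\big(1+q(y)/K_1\big),\qquad K_1^{-1}\lesssim\kappa^2\lesssim K_1,
\end{equation}
where $q$ is a polynomial of degree at most $d$ with bounded coefficients. We shall use the elliptic phase
$$\psi(\eta):=\tfrac12|\eta|^2+\tfrac1{2K_1}q(\eta_2)\eta_1^2.$$
Since $K_1$ is large, Proposition \ref{elliptic} applies to $\psi$ with constants independent of the class.

\smallskip
\emph{Step 2: strips.} Write $G_Q=\sum_iG_{Q,i}$, using a smooth partition of unity in $\xi\cdot u$ at scale $b/N$. By \eqref{O1},
\begin{equation}\label{t1}
\Big\|\sum_Q|G_Q|^2*k_{I_u}\Big\|\lesssim\Big\|\sum_{Q,i}|G_{Q,i}|^2\Big\|.
\end{equation}
Fix $Q,i$ and a point $\xi^0$ in the horizontal spectrum of $G_{Q,i}$. Put $v^0:=\nabla\phi(\xi^0)$ and $s^0:=v^0\cdot u$. Write the points of the spectrum as $(\xi^0,\phi(\xi^0))+(\zeta,\zeta_3)$. Then $|\zeta\cdot n|\lesssim a$ and $|\zeta\cdot u|\lesssim b/N$. On $s(2\omega_j)$, the polynomial $p$ varies by $O(K_1\lambda/K_4)$. So Taylor's formula and \eqref{cp} give
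\begin{equation}\label{parabola}
\zeta_3=v^0\cdot\zeta+\tfrac12p(s^0)(\zeta\cdot n)^2+O\big(1/(Nr)\big).
\end{equation}

\smallskip
\emph{Step 3: moving the strips.} We make the linear change of variables
$$\eta_1:=\frac{\kappa\,\zeta\cdot n}{\Lambda a},\qquad\eta_2:=\frac{\zeta\cdot u}{\Lambda b},\qquad\eta_3:=\frac{r(\zeta_3-v(s_0)\cdot\zeta)}{\Lambda^2},$$
which is the same for all $Q\in\Q$ and all $i$. By \eqref{pq} and \eqref{parabola}, a modulation of $G_{Q,i}$ has spectrum in the set where $|\eta_1|\lesssim K_1^{1/2}/\Lambda$, $|\eta_2|\lesssim1/(N\Lambda)$ and
\begin{equation}\label{moved}
\eta_3=\tilde v\cdot\eta\pm\tfrac12\big(1+q(\tilde v_2)/K_1\big)\eta_1^2+O\big(1/(N\Lambda^2)\big).
\end{equation}
Here
$$\tilde v_1:=\frac{v^0\cdot n-h}{\kappa\Lambda b},\qquad\tilde v_2:=\frac{s^0-s_0}{\Lambda a}.$$
We have $|\tilde v_2|\le2/3$, and $|\tilde v_1|\le1/N$ by \eqref{near}. If the sign in \eqref{moved} is negative, we take the complex conjugate of the function. This reflects the spectrum in the origin, which changes that sign and leaves $\tilde v$ unchanged. So we may assume that the sign is positive.

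Choose $\eta^0$ with $\nabla\psi(\eta^0)=\tilde v$. Then $\eta^0=(0,\tilde v_2)+O(1/N)$. For $\eta$ in the range above,
$$\psi(\eta^0+\eta)=\psi(\eta^0)+\tilde v\cdot\eta+\tfrac12\big(1+q(\tilde v_2)/K_1\big)\eta_1^2+O\big(K_1/(N\Lambda^2)\big).$$
Put $\tilde R:=(K_2\Lambda)^2$. As $N=K_2^3$, both error terms are much smaller than $1/\tilde R$. Thus a further modulation, by $(\eta^0,\psi(\eta^0))$, moves the spectrum into $\{|\eta|\le1,\ |\eta_3-\psi(\eta)|\le1/\tilde R\}$.

\smallskip
\emph{Step 4: conclusion.} Modulation and conjugation do not change $|G_{Q,i}|$, so Proposition \ref{elliptic} applies to this family of functions. In the original coordinates, the horizontal disc of radius $\tilde R^{1/2}$ is the horizontal ellipse with semiaxes $\kappa K_2/a$ along $n$ and $K_2/b$ along $u$. Let $D$ be the centered rectangle with half-sides $K_1K_2/a$ along $n$ and $K_1K_2/b$ along $u$. It contains the ellipse, and its area is at most $K_1^C$ times larger. Hence
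\begin{equation}\label{t2}
\Big\|\sum_{Q,i}|G_{Q,i}|^2\Big\|\lessapprox K_1^C\Big\|\sum_{Q,i}|G_{Q,i}|^2*k_D\Big\|\lesssim K_1^C\Big\|\sum_Q|G_Q|^2*k_D\Big\|,
\end{equation}
where the second step uses \eqref{O2} for $I_u$. By the angle bound in \eqref{near}, $D^\circ$ lies in a bounded dilate of the centered rectangle $\theta$, for every index $j$ in the class. Also $\chi_QF_{j,\theta}$ has horizontal spectrum in $2\theta$. So \eqref{O1} gives
$$|G_Q|^2*k_D\lesssim\sum_\theta|\chi_QF_{j,\theta}|^2*\tilde k_D.$$
The weight $\tilde k_D$ does not depend on $Q$ and can be removed by Young's inequality. Together with \eqref{t1} and \eqref{t2}, this proves \eqref{transf}.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{proof}

\begin{proposition}\label{step}
Let $\F$ be an $r$-system with $rK_7^2\le R$. There are $\Lambda\in[K_1,K_7^2]$ and a $\Lambda r$-system $\F'$ such that
$$\N(\F)\lessapprox1+\Lambda^\ve\N(\F').$$
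\end{proposition}

\begin{proof}
We start from \eqref{NH}. There are $O(R)$ indices $j$, each tile has volume $r^2\gtrsim1$, and $m(\PP)\lesssim R$. So the tiles of mass at most $R^{-10}$ contribute $O(1)$, and only $O(R^{11})$ tiles remain. Lemma \ref{greedy} provides a saturated family $\PP'$ with
$$\N(\F)\lessapprox1+\rho^{1/2}m(\PP').$$
After enlarging the $U\in\U$ by bounded factors and pigeonholing, we may assume that all $E_U$ have the same sides $l\ge w$. By \eqref{contain}, $w\ge b$.

\smallskip
\textbf{Case 1: $lw\le K_4ab$.} By \eqref{count}, each $\PP_U$ involves $O(K_4)$ indices $j$. With $g_U:=\sum_{P\in\PP_U}|F_j|^2\one_P$, inequality \eqref{holder} gives
$$\rho^{1/2}m(\PP')\lesssim\sum_U\int g_U^{3/2}\lesssim K_4^{1/2}\sum_j\|F_j\|_3^3.$$

\textbf{Case 2: $w\ge K_1b$.} Lemma \ref{refine}(2) gives $\rho^{1/2}m(\PP')\lessapprox\N[K_1]$.

\smallskip
\textbf{Case 3.} Otherwise \eqref{thincase} holds, and Proposition \ref{thinprop} applies.

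\smallskip
Inserting Proposition \ref{onecell}, we find in all cases that
\begin{multline*}
\N(\F)\lessapprox1+\N[K_1]+K_1^C\N[K_2^2]+K_2^C\N[K_3]\\
+K_4^C\big(\N[K_5]+\N[K_5^2]\big)+K_5^C\N[K_6^2]+K_6^C\N[K_7^2].
\end{multline*}
The coefficient of each term $\N[\Lambda]$ is $O(\Lambda^{C\ve'})$, and $C\ve'\le\ve$ by the choice of $\ve'$. We keep the largest term.
\end{proof}

\subsection{Completing the proof}
The single cell $\Sigma$ is a $1$-system with $\N=\|F\|_3^3$. We apply Proposition \ref{step} repeatedly until we reach an $r$-system $\F$ with $R/K_7^2<r\le R$. Each step multiplies the scale by at least $K_1$, so the number of steps is bounded in terms of $\ve$. The factors $\Lambda^\ve$ multiply to at most $R^\ve$. Therefore
\begin{equation}\label{iter}
\|F\|_3^3\lessapprox R^\ve\big(1+\N(\F)\big).
\end{equation}

It remains to estimate $\N(\F)$. If a tile of $j$ lies in a plank $U$ of length $r$, then $\nabla\phi(\omega_j)\subset v_U+CE_U$. These cells have bounded overlap and lie in a set of measure $O(|E_U|)$. Hence \eqref{L2} gives
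$$m(\PP[U])\lesssim R\|f\|_\infty^2|E_U|=Rr^{-3}\|f\|_\infty^2|U|,\qquad m(\PP)\lesssim R\|f\|_2^2.$$
By \eqref{NH} and Proposition \ref{kakeya},
$$\N(\F)\lessapprox(R/r)^{3/2}\|f\|_\infty\|f\|_2^2\le K_7^3\le R^\ve.$$
Together with \eqref{iter}, this proves \eqref{goal}. Theorem \ref{main3} follows, and with it Theorems \ref{main2} and \ref{main1}. \qed

\end{document}
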